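\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Berk}{\mathsf{P}_v}
\newcommand{\hh}{\hat h_f}
\newcommand{\eps}{\varepsilon}

\title[Ramification and uniform boundedness]{Ramification of small graphs and uniform boundedness of preperiodic points in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
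For separable non-isotrivial rational maps over a function field of positive characteristic, we bound the number of rational preperiodic points in terms of the degree of the map and the genus of the field, and we prove the dynamical Lang conjecture. This gives the uniform boundedness of torsion, conjectured by Poonen, for Drinfeld modules of given rank over a given global field.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $K=k(B)$ be the function field of a smooth projective curve $B$ of genus $g$ over $k$. A rational map $f\in K(z)$ of degree $d\ge2$ is an algebraic family of dynamical systems on $\P^1$ parametrized by $B$, and a point $x\in\P^1(K)$ is a graph in $B\times\P^1$. The map $f$ is \emph{isotrivial} if it is conjugate over $\overline K$ to an element of $k(z)$. It is \emph{separable} if its derivative is not identically zero, which is automatic when $p\nmid d$. The \emph{canonical height} of $x$ is $\hh(x):=\lim_n d^{-n}\deg f^n(x)$, where $f^n(x)$ is seen as a morphism $B\to\P^1$. It vanishes on preperiodic points. For a single map, points of small height are governed by a theorem of Baker \cite{Ba2}.

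\begin{theorem}
If $f$ is not isotrivial, there exists $\eps>0$, depending on $f$, such that the set $\{x\in\P^1(K):\hh(x)\le\eps\}$ is finite.
\end{theorem}

Two conjectures ask for uniformity in $f$. The function field form of the conjecture of Morton and Silverman \cite{MS} predicts that the number of preperiodic points in $\P^1(K)$ is bounded in terms of $d$ and $K$. The dynamical Lang conjecture \cite[Conjecture 4.98]{Si} predicts that the height of any other point is at least a fixed multiple of the size of $f$.

Bounds which depend on the number of places of bad reduction are due to Benedetto \cite{Be}, Canci and Paladino \cite{CP}, and Yap \cite{Ya}. Uniform bounds in positive characteristic were obtained by Doyle and Poonen \cite{DP} for $z^d+c$ with $p\nmid d$, and by Doyle and Faber \cite{DF} for some other one-parameter families. In characteristic zero, Looper \cite{Lo} treated polynomials under the $abcd$ conjecture, Ji and Xie \cite{JX} treated every one-parameter family of rational maps by means of bifurcation theory, and Looper and Yap \cite{LY} settled the analogous questions for abelian varieties by means of Arakelov's inequality. Complex bifurcation theory is not available in characteristic $p$, and Arakelov's inequality fails there.\\

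Our argument resembles the construction of equilibrium webs by Berteloot and Br\'evard \cite{BB}, which builds on work of Dinh and Sibony \cite{DS}. They bound the total ramification of a large family of graphs and discard, by double counting, the graphs which carry it. What remains is incomplete and only approximately invariant, but it suffices to produce an invariant holomorphic motion. We work with the graphs of a long orbit of small points. The motion which comes out is infinitesimal: it is a rational vector field interpolating the velocities of most of the graphs. Its invariance allows us to descend the whole family from $K$ to $K^p$, and this cannot be repeated forever unless $f$ is isotrivial.

The size of $f$ will be measured as follows.

\begin{definition}
Let $v$ be a place of $K$. A \emph{normalized lift} of $f$ at $v$ is a pair $F=(F_0,F_1)$ of binary forms of degree $d$ which represents $f$ and whose coefficients have minimal valuation $0$. We denote by $r_v$ the minimum of $\ord_v\Res F$ over the normalized lifts of all the $\PGL_2(K)$-conjugates of $f$. The place $v$ is \emph{good} if $r_v=0$ and \emph{bad} otherwise. The degree of the \emph{minimal resultant} of $f$ is $r(f):=\sum_v r_v$.
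\end{definition}

The integer $r(f)$ is positive when $f$ is not isotrivial \cite{Ba2}. Our main result reads as follows.

\begin{theorem}\label{main}
For all $d\ge2$ and $g\ge0$ there exist constants $N_{d,g}$ and $\eps_{d,g}>0$, independent of $k$ and of $p$, with the following property. Let $K$ be a function field of genus $g$ over $k$ and let $f\in K(z)$ be a non-isotrivial map of degree $d$. Then:
\begin{itemize}
\item[i)] $f$ has at most $N_{d,g}$ periodic points in $\P^1(K)$;
\item[ii)] if $f$ is separable, it has at most $N_{d,g}$ preperiodic points in $\P^1(K)$;
\item[iii)] if $f$ is separable, $\hh(x)>\eps_{d,g}\,r(f)$ for every non-preperiodic $x\in\P^1(K)$.
\end{itemize}
\end{theorem}

Extending the constants, one sees that the theorem applies to every global function field. Since wild ramification is allowed, it also applies to Drinfeld modules.

\begin{corollary}\label{drinfeld}
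Let $\mathcal A$ be the ring of functions regular away from one closed point on a smooth projective curve over a finite field, and let $L$ be a finite extension of its field of fractions. For every Drinfeld $\mathcal A$-module $\phi$ of rank $\rho$ over $L$, the order of $\phi(L)_{\rm tors}$ is bounded in terms of $\mathcal A$, $\rho$ and the genus of $L$ only.
\end{corollary}

The existence of a bound depending only on $\mathcal A$, $\rho$ and $L$ was conjectured by Poonen \cite{Po}, who proved it for $\rho=1$. Partial results in higher rank are due, among others, to Schweizer \cite{Sc}, P\'al \cite{Pa} and Ingram \cite{In}. To our knowledge the conjecture was open in general, already for $\rho=2$.\\

\noindent{\bf Notations:} At a place $v$ we fix a uniformizer $\pi\in K$, we set $|\cdot|=\exp(-\ord_v)$ and we denote by $\C_v$ a completed algebraic closure of $K$. Points of $\P^1(\C_v)$ are always represented by vectors $x=(x_0,x_1)$ with $\|x\|:=\max(|x_0|,|x_1|)=1$, and $x\wedge y:=x_0y_1-x_1y_0$. We fix $t\in K\setminus K^p$ and write $x':=dx/dt$, so that $x'=0$ if and only if $x\in K^p$. The derivative of $f$ with respect to $z$ is $f_z$, and $\dot f$ is obtained by applying $d/dt$ to the coefficients of $f$. The set of bad places is $S_f$, and $\#X$ is the cardinality of $X$.

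\section{The role of Frobenius descent in uniform boundedness}\label{sec2}

We first recall the potential theory that we need. It is valid in any characteristic and for inseparable maps as well; see \cite[Chapters 9 and 10]{BR} and \cite{FR2}.

Fix a place $v$ and let $\Berk$ be the Berkovich projective line over $\C_v$. We denote by $\ell$ the length measure of the tree $\Berk\setminus\P^1(\C_v)$. A \emph{vertex} is an image of the Gauss point under $\PGL_2(K)$. The vertices span the Bruhat--Tits tree, whose \emph{edges} have length one, and the ray joining a vertex to a point of $\P^1(K)$ lies in that tree. The \emph{branches} at a vertex $\xi$ are the components of $\Berk\setminus\{\xi\}$. They are indexed by $\P^1(k)$ and each of them contains exactly one edge issued from $\xi$. The \emph{shadow} of $\zeta$ seen from $\xi$ is the closed disc
$$D_\xi(\zeta):=\{x\in\Berk:\zeta\in[\xi,x]\}.$$

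A $K$-rational coordinate is \emph{adapted} to $\xi$ if $\xi$ is its Gauss point. In such a coordinate, $(x\cdot y)_\xi:=-\log|x\wedge y|$ is the length of $[\xi,x]\cap[\xi,y]$. If $F$ is a normalized lift of $f$ in that coordinate, we set
$$r(\xi):=\ord_v\Res F,\qquad \psi(x):=\log\|F(x)\|\in[-r(\xi),0],\qquad \gamma:=\sum_{j\ge0}d^{-j-1}\psi\circ f^j .$$
Thus $r_v=\min_\xi r(\xi)$. The \emph{equilibrium measure} $\mu$ of $f$ is a probability measure on $\Berk$ such that $f^*\mu=d\mu$. It is also the equilibrium measure of the iterates of $f$, and it equals $\delta_\xi$ when $r(\xi)=0$. We shall use three formulas, in which $D$ stands for $D_\xi(\zeta)$ and $x\neq y$.

\medskip
\noindent{\bf Potential formula:} $\gamma$ extends continuously to $\Berk$, and $\gamma(\xi)-\gamma(x)=\int_{[\xi,x]}\mu(D)\,d\ell(\zeta)$.

\medskip
\noindent{\bf Green formula:} the function $G_v(x,y):=(x\cdot y)_\xi+\gamma(x)+\gamma(y)+\frac{r(\xi)}{d(d-1)}$ satisfies
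$$G_v(x,y)=\int\big(\mathbf 1_D(x)-\mu(D)\big)\big(\mathbf 1_D(y)-\mu(D)\big)\,d\ell(\zeta).$$

\noindent{\bf Product formula:} $\sum_vG_v(x,y)=\hh(x)+\hh(y)$ for $x,y\in\P^1(K)$.

\medskip
In the Green formula, the two sides differ by a constant because of the potential formula. This constant vanishes because $G_v$ is the Arakelov--Green function normalized by $\iint G_v\,d\mu\,d\mu=0$ (see \cite[Section 10.2]{BR}). For a signed measure $\lambda$ of total mass zero we also set
$$\|\lambda\|^2:=\int\lambda(D_\xi(\zeta))^2\,d\ell(\zeta).$$
Neither $G_v$ nor $\|\lambda\|$ depends on $\xi$. Indeed, moving $\xi$ along a segment only affects the shadows of the points of that segment, and for almost all of them it replaces the shadow by its complement, up to a set of mass zero.\\

An \emph{orbit segment} is a set $X=\{x_0,\dots,x_{N-1}\}$ of $N$ distinct points of $\P^1(K)$ such that $x_{i+1}=f(x_i)$ for $i<N-1$. Theorem \ref{main} is a consequence of the following key lemma, to which Section \ref{sec3} is devoted.

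\begin{lemma}\label{key}
There exist $N_0\ge2d+2$ and $\eps_0>0$, depending only on $d$ and $g$, with the following property. Let $f\in K(z)$ have degree $d$ and let $X$ be an orbit segment such that $\#X\ge N_0$ and $\hh\le\eps_0\,r(f)$ on $X$. Then $X$ contains $2d+2$ consecutive points whose cross-ratios all belong to $K^p$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
We start with a remark. If $K_1$ is a subfield of $K$ and $f$ maps $2d+1$ points of $\P^1(K_1)$ into $\P^1(K_1)$, then $f\in K_1(z)$. Indeed, the interpolation conditions form a linear system in the coefficients of a lift. This system is defined over $K_1$, and all its non-zero solutions represent $f$.

Call an orbit segment \emph{admissible} if it satisfies the hypotheses of Lemma \ref{key} and if it is either a whole cycle or free of critical points. We claim that a map which has an admissible segment $X$ is isotrivial.

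By Lemma \ref{key}, after a conjugation by $\PGL_2(K)$, there are $2d+2$ consecutive points of $X$ in $\P^1(K^p)$. By the remark $f\in K^p(z)$, so the later points of $X$ lie in $\P^1(K^p)$ too. If $X$ is a cycle, this means that $X\subset\P^1(K^p)$. Otherwise we go backwards. If $x_{i+1}\in\P^1(K^p)$ then, in affine charts defined over $k$, we have $0=x_{i+1}'=f_z(x_i)\,x_i'$. As $x_i$ is not critical, $x_i\in\P^1(K^p)$. Hence $X\subset\P^1(K^p)$ in both cases.

The field $K^p$ is a function field of genus $g$ over $k$, and every place of $K$ has ramification index $p$ over it. When $K$ is replaced by $K^p$, the canonical height is divided by $p$, while the new value of $r(f)$ is at least $r(f)/p$. So $X$ is still admissible over $K^p$. By induction, the cross-ratios of $X$ belong to $\bigcap_{n}K^{p^n}=k$. After a conjugation $X\subset\P^1(k)$, and $f\in k(z)$ by the remark. The claim is proved.

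Assume now that $f$ is not isotrivial. A cycle in $\P^1(K)$ of length at least $N_0$ would be admissible, so all periods are smaller than $N_0$. This gives i).

If $f$ is separable, it has at most $2d-2$ critical points. Set $M:=(2d-1)(N_0+1)$ and $\eps_{d,g}:=d^{-M}\eps_0$, and let $x\in\P^1(K)$ satisfy $\hh(x)\le\eps_{d,g}\,r(f)$. If the first $M$ points of the orbit of $x$ were distinct, $N_0$ consecutive ones among them would be non-critical and would form an admissible segment. Hence the orbit of $x$ has fewer than $M$ points, which gives iii). Moreover $x$ is then one of the at most $d^{M+M!}+d^M$ solutions of $f^{M+M!}(x)=f^M(x)$, which gives ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{drinfeld}]
Fix a non-constant $a\in\mathcal A$, let $k$ be an algebraic closure of the constant field of $L$, and set $K:=Lk$. The fields $K$ and $L$ have the same genus. The polynomial $f:=\phi_a$ has degree $\#(\mathcal A/a\mathcal A)^\rho$ and $f_z=a$. It is thus separable, and it is not isotrivial since its multiplier at $0$ is not in $k$. Every torsion point of $\phi$ is preperiodic for $f$, so Theorem \ref{main} ii) applies.
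\end{proof}

We close this section with two limitations. First, our constants depend on the genus of $K$. We do not prove the stronger forms of the conjectures of Morton--Silverman and Poonen, in which only the degree of the field over a fixed rational subfield appears, whereas \cite{DP} gives that stronger form for $z^d+c$. Secondly, every point is critical for an inseparable map. The backward step of the descent then breaks down, and for such maps we only obtain assertion i).

\section{Proof of Lemma \ref{key}}\label{sec3}

For a set $Y\subset\P^1(K)$ with $q\ge2$ elements, we put
$$E_v(Y):=\frac1{q(q-1)}\sum_{x\ne y\in Y}G_v(x,y),\qquad n_q:=\lceil\log_dq\rceil,\qquad \tau_q:=\frac{2n_q}{q-1}+\frac2q .$$
Note that $\tau_q\to0$. The product formula gives
\begin{equation}\label{sumE}
\sum_vE_v(Y)\le2\max_Y\hh .
\end{equation}
The proof has five steps. The first one follows Baker \cite{Ba1} and Favre and Rivera-Letelier \cite{FR1}; the fact that small points seldom meet at good places is also central in \cite{Lo}. The next two exploit the conflict between equidistribution and the discreteness of the valuation, an idea of Hindry and Silverman \cite{HS} which is also used in \cite{LY}. The last two set up an alternative between a height inequality and a Riccati equation, of a kind familiar in Diophantine approximation over function fields (see \cite{Vo}).\\

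{\it Step $1$: A large family of small graphs has little ramification.}

\begin{lemma}\label{tail}
Let $\xi$ be a vertex, $r:=r(\xi)$, $n\ge1$ and $x\in\P^1(\C_v)$. The integral of $\mu(D_\xi(\zeta))$ over the part of $[\xi,x]$ at distance more than $2nr$ from $\xi$ is at most $rd^{-n}$.
\end{lemma}

\begin{proof}
We may assume $r>0$. Since $|F(x)\wedge F(y)|\le|x\wedge y|$ and $\psi\ge-r$, we have $(f(x)\cdot f(y))_\xi\ge(x\cdot y)_\xi-2r$. Moreover $\psi(x)=\psi(y)$ whenever $(x\cdot y)_\xi>r$. So, if $(x\cdot y)_\xi\ge2nr$, the first $n$ terms of the series defining $\gamma$ agree at $x$ and $y$, and
$$|\gamma(x)-\gamma(y)|\le r\sum_{j\ge n}d^{-j-1}\le rd^{-n}.$$
By continuity this remains true when $y$ is the point of $[\xi,x]$ at distance $2nr$ from $\xi$. The potential formula concludes.
\end{proof}

Choose a vertex $o$ with $r(o)=r_v$ and set $T:=2n_qr_v$. For $y\in Y$, let $y_T$ be the vertex of $[o,y]$ at distance $T$ from $o$, and let $\nu:=\frac1q\sum_{y\in Y}\delta_{y_T}$.

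\begin{lemma}\label{energy}
One has $\|\nu-\mu\|^2\le E_v(Y)+\tau_qr_v$.
\end{lemma}

\begin{proof}
Write $D=D_o(\zeta)$ and $u=\#(Y\cap D)/q$. By the Green formula,
$$E_v(Y)=\int\Big(\frac{u(qu-1)}{q-1}-2u\mu(D)+\mu(D)^2\Big)d\ell(\zeta).$$
When $\zeta$ is within distance $T$ of $o$, we have $\nu(D)=u$ and the integrand equals
$$(\nu(D)-\mu(D))^2-\frac{u(1-u)}{q-1}.$$
The integral of $u$ over this region is $T$. Elsewhere $\nu(D)=0$ and the integrand is at least $\mu(D)^2-2u\mu(D)$. By Lemma \ref{tail}, the integral of $u\mu(D)$ over this second region is at most $r_vd^{-n_q}\le r_v/q$. Hence $E_v(Y)\ge\|\nu-\mu\|^2-T/(q-1)-2r_v/q$.
\end{proof}

At a good place, $G_v(x,y)=(x\cdot y)_o$ is a non-negative integer. It is positive exactly when $x$ and $y$ lie in the same branch at $o$, and we then say that their graphs \emph{meet} at $v$. Thus $c(x,y):=\sum_{v\notin S_f}G_v(x,y)$ bounds the number of good places at which $x$ and $y$ meet. We define the \emph{ramification} of a set $X$ of $N$ points by
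$$\Ram(X):=\frac1{N(N-1)}\sum_{x\ne y\in X}c(x,y)=\sum_{v\notin S_f}E_v(X).$$
By Lemma \ref{energy} we have $E_v(X)\ge-\tau_Nr_v$ at the bad places, so \eqref{sumE} yields
\begin{equation}\label{ram}
\Ram(X)\le2\max_X\hh+\tau_N\,r(f).
\end{equation}

\medskip
{\it Step $2$: At a bad place, the equilibrium measure stays away from the vertices.}\\

The measure $\mu$ has no atom unless $f$ has potentially good reduction \cite{FR2}. We need two uniform statements in this spirit. Set $C:=32d^2(d+1)^2$.

\begin{lemma}\label{res}
For every vertex $\xi$ one has $r(\xi)\le C\|\delta_\xi-\mu\|^2$.
\end{lemma}

\begin{proof}
Assume $r:=r(\xi)>0$. One of the components of $F$, say $F_0$, has a unit coefficient. If $\alpha_1,\dots,\alpha_d$ are its zeros, then $|\Res F|=\prod_i|F_1(\alpha_i)|$, so $\psi(\alpha_i)\le-r/d$ for some $i$. On the other hand $\psi$ takes the value $0$ on $\P^1(\C_v)$. Since $\psi=d\gamma-\gamma\circ f$ and $\gamma\le\gamma(\xi)$, there exists $x\in\P^1(\C_v)$ such that
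$$\int_{[\xi,x]}\mu(D_\xi(\zeta))\,d\ell(\zeta)=\gamma(\xi)-\gamma(x)\ge\frac r{d(d+1)} .$$
As $d^4\ge2d(d+1)$, Lemma \ref{tail} with $n=4$ shows that the initial segment of length $8r$ contributes at least $r/(2d(d+1))$ to this integral. By the Cauchy--Schwarz inequality, the integral of $\mu(D_\xi(\zeta))^2$ over that segment is at least $r/C$.
\end{proof}

Let $\Sigma$ be a finite set of branches at a vertex $\xi$ and let $0<\delta<1$. In each of these branches, take the point at distance $\delta$ from $\xi$ on the edge issued from $\xi$. We denote by $U(\xi,\Sigma,\delta)$ the complement of the shadows, seen from $\xi$, of these points. It is an open neighbourhood of $\xi$, which shrinks as $\delta$ decreases.

\begin{lemma}\label{atoms}
For every $\eta>0$ there is an integer $J=J(d,\eta)\ge2$ with the following property. If $v$ is bad then, at every vertex $\xi$, there is a set $\Sigma$ of at most $J$ branches such that $\mu(U(\xi,\Sigma,1/J))\le\eta$.
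\end{lemma}

\begin{proof}
Let $\varphi$ be an iterate of $f$, of degree $\Delta$. We first check that $\varphi(\xi)$ is a vertex. Work in a coordinate adapted to $\xi$. For $a\in K$, the Gauss norm of $\varphi-a$ is $|\pi|^s$ for some integer $s$. If the reduction of $(\varphi-a)/\pi^s$ is a constant $c\in k$, replacing $a$ by $a+c\pi^s$ increases $s$. This process stops since $\varphi$ is not constant. When it does, $\varphi(\xi)$ is the vertex given by the disc of centre $a$ and radius $|\pi|^s$.

We may therefore use coordinates adapted to $\xi$ at the source and to $\varphi(\xi)$ at the target. A normalized lift of $\varphi$ then has the form
$$\Phi=h\,\Phi_0+\pi\,\Phi_1 .$$
Here $\Phi_1$ has integral coefficients, $\Phi_0$ is a pair of coprime forms over $k$ whose degree $\Delta_0\ge1$ is the local degree of $\varphi$ at $\xi$, and $h$ is a form over $k$ of degree $\Delta-\Delta_0$.

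Let $\Sigma'\subset\P^1(k)$ be a finite set of branches at $\varphi(\xi)$. Let $\Sigma$ consist of the zeros of $h$ and of the preimages of $\Sigma'$ under $\Phi_0$, so that $\#\Sigma\le\Delta(1+\#\Sigma')$. Set $U:=U(\xi,\Sigma,\frac1{2\Delta})$ and $U':=U(\varphi(\xi),\Sigma',\frac12)$. We claim that
\begin{equation}\label{pull}
\mu(U)\le\frac{\Delta_0}\Delta\,\mu(U').
\end{equation}
If $x\in U\cap\P^1(\C_v)$ and $\beta\in\Sigma'$, then $|h(x)\,(\Phi_0(x)\wedge\beta)|>|\pi|^{1/2}$. Hence $|\Phi(x)\wedge\beta|>|\pi|^{1/2}$, and $\varphi(x)\in U'$. Next, let $w\in\P^1(\C_v)$. The form $h\,(\Phi_0\wedge w)$ has degree $\Delta$ and Gauss norm $1$, so its supremum on a closed disc of radius $|\pi|^{1/(2\Delta)}$ is at least $|\pi|^{1/2}$. By Rouch\'e's theorem, it has as many zeros as $\Phi\wedge w$ in such a disc. Applying this to the discs centred at the zeros of $h$, we find that $w$ has at least $\Delta-\Delta_0$ preimages outside $U$.

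Thus the number $n_U(w)$ of preimages of $w$ in $U$, counted with multiplicity, satisfies $n_U\le\Delta_0\mathbf 1_{U'}$ on $\P^1(\C_v)$. The function $n_U$ is lower semicontinuous on $\Berk$ because $U$ is open. The points of $\P^1(\C_v)$ are dense in $\Berk$, and also in each of the closed discs which form the complement of $U'$. So the inequality holds on $\Berk$. Since $\varphi^*\mu=\Delta\mu$, we have $\Delta\mu(U)=\int n_U\,d\mu$, and \eqref{pull} follows.

Now fix an integer $l\ge1/\eta$ and set $\xi_j:=f^j(\xi)$. Suppose first that $\xi_0,\dots,\xi_{l-1}$ are distinct. Let $\Sigma_j$ be the set of branches at $\xi_j$ which contain one of the other $l-1$ vertices. The sets $U(\xi_j,\Sigma_j,\frac12)$ are pairwise disjoint, so one of them has measure at most $\eta$. We apply \eqref{pull} with the corresponding $\varphi=f^j$ and $\Sigma'=\Sigma_j$.

Otherwise $\xi_l$ is periodic, of period $s\le l$. The local degree of $f^s$ at $\xi_l$ is at most $d^s-1$. If not, $f^s$ would have good reduction at $\xi_l$, so that $\mu=\delta_{\xi_l}$, and Lemma \ref{res} would give $r(\xi_l)=0$. Choose $i$ such that $(1-d^{-l})^i\le\eta$. As local degrees are multiplicative, $\varphi=f^{l+is}$ satisfies $\Delta_0/\Delta\le\eta$, and we apply \eqref{pull} with $\Sigma'=\emptyset$.

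In both cases $\Delta\le d^{l+il}$, and $J:=2(l+1)d^{l+il}$ is suitable.
\end{proof}

{\it Step $3$: At a bad place, a set of small energy spans a deep tree.}\\

Let $Y\subset\P^1(K)$ have $q$ elements. If an edge $e$ splits $Y$ into two non-empty parts, denote their cardinalities by $j_e$ and $q-j_e$. Summing over all such edges, we define
$$\kappa_v(Y):=\sum_e\frac{(j_e-1)(q-j_e-1)}{q-1}.$$
The terms are non-negative and only finitely many are non-zero.

\begin{lemma}\label{deep}
For every integer $A\ge1$ there exist $b>0$ and $q_0\ge4$, depending only on $d$ and $A$, such that for every bad place $v$ and every $Y\subset\P^1(K)$ with $q\ge q_0$ elements,
$$\frac{\kappa_v(Y)}q+b\,E_v(Y)\ge A+\frac{r_v}{96\,C}.$$
\end{lemma}

\begin{proof}
Let $\nu$ be as in Lemma \ref{energy}. Choose a vertex $o'$ at which every branch has $\nu$-mass at most $1/2$, for instance one minimizing the mean distance to the points $y_T$. It lies in the convex hull of these points. For an edge $e$, let $j_e\le q/2$ be the number of $y\in Y$ such that $e\subset[o',y_T]$. If $j_e>0$, the edge $e$ lies within distance $T$ of $o$, so it also splits $Y$ into parts of cardinalities $j_e$ and $q-j_e$. Set
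$$\Theta:=\frac1q\sum_{j_e\ge2}j_e .$$
Since $(j-1)(q-j-1)/(q-1)\ge j/6$ for $2\le j\le q/2$, we have
\begin{equation}\label{theta}
\kappa_v(Y)/q\ge\Theta/6 .
\end{equation}

We bound $\Theta$ from below in two ways. At most $2Tq$ edges satisfy $j_e=1$. Hence
$$\|\delta_{o'}-\nu\|^2=\sum_e(j_e/q)^2\le\Theta+2T/q\le\Theta+2\tau_qr_v .$$
By Lemma \ref{res} and the triangle inequality, $r_v\le r(o')\le2C(\Theta+2\tau_qr_v+\|\nu-\mu\|^2)$. As soon as $\tau_q\le1/(8C)$, this gives
\begin{equation}\label{first}
\Theta+\|\nu-\mu\|^2\ge r_v/(4C).
\end{equation}

For the second bound, set $M:=48A$ and $W_0:=1$. For $0\le i<M$, define inductively
$$\eta_i:=\frac1{4MW_i},\qquad J_i:=J(d,\eta_i),\qquad W_{i+1}:=W_iJ_i ,$$
and let $\eta:=\min_i\eta_iJ_i^{-3/2}$. We claim that
\begin{equation}\label{second}
\Theta\ge12A\qquad\text{if }\ \|\nu-\mu\|\le\eta\ \text{ and }\ q\ge4W_M .
\end{equation}
Fix a vertex $\xi$ and an index $i$, and let $\Sigma$ be given by Lemma \ref{atoms} for $\eta_i$. For a branch $\beta\in\Sigma$, let $D_\beta\subset\beta$ be the disc which is removed in the definition of $U(\xi,\Sigma,1/J_i)$. Let $\zeta$ run over the initial segment of length $1/J_i$ of the edge issued from $\xi$ in $\beta$. Then $\mu(D_\xi(\zeta))\ge\mu(D_\beta)$, whereas $\nu(D_\xi(\zeta))=\nu(\beta)$ because $\nu$ is carried by vertices. Therefore $\nu(\beta)\ge\mu(D_\beta)-J_i^{1/2}\|\nu-\mu\|$. Summing over $\Sigma$, we see that at most $J_i$ branches at $\xi$ carry a $\nu$-mass at least $1-2\eta_i$.

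It follows by induction on $i$ that there are at most $W_i$ vertices at distance $i$ from $o'$ whose shadows, seen from $o'$, have total $\nu$-mass at least $1-i/(2M)$. Indeed, to pass from $i$ to $i+1$, we keep at each of these vertices the neighbours which are further from $o'$ and lie in the branches just selected. The mass which is lost is at most $2\eta_iW_i=1/(2M)$.

For $i=M$ the total mass is at least $1/2$, and the shadows of mass at most $1/q$ contribute at most $W_M/q\le1/4$. Hence, for at least $q/4$ points $y\in Y$, the first $M$ edges of $[o',y_T]$ satisfy $j_e\ge2$. So $\Theta\ge M/4$, which is \eqref{second}.

Set $b:=\max(1/6,\,2A/\eta^2)$. By \eqref{first} and \eqref{second}, for $q$ large enough,
$$\Theta+6b\|\nu-\mu\|^2\ge\max\Big(12A,\frac{r_v}{4C}\Big)\ge6A+\frac{r_v}{8C}.$$
Together with \eqref{theta} and Lemma \ref{energy}, this gives
$$\kappa_v(Y)/q+bE_v(Y)\ge A+r_v/(48C)-b\tau_qr_v.$$
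It remains to take $q_0$ so large that $b\tau_q\le1/(96C)$ for $q\ge q_0$.
\end{proof}

{\it Step $4$: Deep trees force a relation between positions and velocities.}\\

Fix an affine coordinate $z$ and an even integer $q=2m$. For $x\in K$, set
$$w(x):=(1,x,\dots,x^{m-1},\ x',xx',\dots,x^{m-1}x')\in K^q .$$
The next lemma is our substitute for Arakelov's inequality. It rests on a classical identity for the matrices of divided differences introduced by L\"owner \cite{Lw}.

\begin{lemma}\label{loewner}
Let $Y\subset K$ have $q$ elements, and let $S$ be a finite set of places outside which all the differences of distinct elements of $Y$ are units. If the vectors $w(x)$, $x\in Y$, are linearly independent over $K$, then
$$\frac1q\sum_v\kappa_v(Y)\le2\,(2g-2+\#S).$$
\end{lemma}

\begin{proof}
Let $\mathcal W\ne0$ be the determinant of these vectors. Consider a partition $Y=I\sqcup I^c$ with $\#I=m$, and put $\Pi_I:=\prod_{x\in I,\,y\in I^c}(x-y)$. We first show that
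\begin{equation}\label{identity}
\mathcal W=\pm\,\Pi_I\,\det\Big(\frac{x'-y'}{x-y}\Big)_{x\in I,\,y\in I^c}.
\end{equation}
Let $M_1,M_2$ be the Vandermonde matrices of $I$ and $I^c$, and let $Z_1,Z_2$ be the diagonal matrices of the derivatives of their elements. Set $\Lambda:=M_1M_2^{-1}$. Taking a Schur complement, we get
$$\pm\mathcal W=\det\begin{pmatrix}M_2&Z_2M_2\\M_1&Z_1M_1\end{pmatrix}=(\det M_2)^2\det(Z_1\Lambda-\Lambda Z_2).$$
By Lagrange's formula, $\Lambda_{xy}=R(x)/((x-y)R_z(y))$, where $R(z):=\prod_{y\in I^c}(z-y)$. Since $\prod_{x\in I}R(x)=\Pi_I$ and $\prod_{y\in I^c}R_z(y)=\pm(\det M_2)^2$, the identity \eqref{identity} follows.

The differential $d(x-y)/(x-y)$ has at most simple poles, all of them in $S$. So, at every place $v$ and for \emph{every} $I$, the non-zero $m$-fold differential $\omega:=\mathcal W\,dt^{\otimes m}$ satisfies
$$\ord_v\omega\ge\ord_v\Pi_I-m\mathbf 1_S(v).$$
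The divisor of $\omega$ has degree $m(2g-2)$, and $\sum_v\ord_v\Pi_I=0$ for each $I$. Denoting by ${\rm mean}_I$ the average over all the choices of $I$, we obtain
\begin{equation}\label{maxmean}
\sum_v\Big(\max_I\ord_v\Pi_I-{\rm mean}_I\ord_v\Pi_I\Big)\le m\,(2g-2+\#S).
\end{equation}

Fix $v$ and let $\xi$ be the Gauss point of $z$. One has $\ord_v(x-y)=(x\cdot y)_\xi-\log^+|x|-\log^+|y|$, and the contribution of the last two terms to $\ord_v\Pi_I$ does not depend on $I$. For an edge $e$, let $Y_e$ be the set of $y\in Y$ such that $e\subset[\xi,y]$, and let $j_e:=\#Y_e$. Up to a constant independent of $I$,
$$\ord_v\Pi_I=\sum_e\#(Y_e\cap I)\,\#(Y_e\cap I^c).$$
The mean of the term indexed by $e$ is $qj_e(j_e-1)/(4(q-1))$. Any two of the sets $Y_e$ are nested or disjoint, so $Y$ can be ordered in such a way that they are all intervals. If $I$ consists of every other point for this order, the term indexed by $e$ equals $\lfloor j_e^2/4\rfloor$, for all $e$ simultaneously. Now
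$$\Big\lfloor\frac{j^2}4\Big\rfloor-\frac{qj(j-1)}{4(q-1)}=
\begin{cases}\dfrac{j(q-j)}{4(q-1)}&\text{if $j$ is even,}\\[3mm]
\dfrac{(j-1)(q-j-1)}{4(q-1)}&\text{if $j$ is odd.}\end{cases}$$
Hence the term indexed by $v$ in \eqref{maxmean} is at least $\kappa_v(Y)/4$, and the lemma follows.
\end{proof}

{\it Step $5$: Construction of an invariant infinitesimal motion.}\\

We now fix the constants. Apply Lemma \ref{deep} with $A:=4g+2$, take an even integer $q=2m\ge q_0$, and set $\theta:=1/(8d+8)$. Then choose $\eps_0>0$ and $N_0\ge m/\theta+8d+2$ such that
\begin{equation}\label{choice}
4q^2\theta^{-q}(2\eps_0+\tau_N)+2b\eps_0\le\frac1{96\,C}\qquad\text{for all }N\ge N_0 .
\end{equation}
All these numbers depend only on $d$ and $g$.

Let $X=\{x_0,\dots,x_{N-1}\}$ be as in Lemma \ref{key}. If $r(f)=0$, all the places are good and $\Ram(X)=0$ by \eqref{ram}. The cross-ratios of $X$ are then units at every place, so they belong to $k\subset K^p$. We may thus assume that $S_f\neq\emptyset$.

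By averaging over all triples, we find distinct points $a_0,a_1,a_\infty\in X$ such that
$$c(a_0,a_1)+c(a_0,a_\infty)+c(a_1,a_\infty)+\frac1{N-1}\sum_{x\in X^*}c(x,a_\infty)\le4\Ram(X),$$
where $X^*:=X\setminus\{a_\infty\}$. We use the coordinate $z$ in which these points are $0,1,\infty$.

\begin{lemma}\label{hyper}
There is a hyperplane of $K^q$ which contains $w(x)$ for all but at most $\theta(N-1)$ points $x\in X^*$.
\end{lemma}

\begin{proof}
Assume the contrary. Choosing the points one after the other, we find at least $\theta^q(N-1)^q$ ordered $q$-tuples in $X^*$ whose images under $w$ are linearly independent.

For a $q$-tuple $Y$ of distinct points of $X^*$, let
$$s(Y):=c(a_0,a_1)+c(a_0,a_\infty)+c(a_1,a_\infty)+\sum_{x\in Y}c(x,a_\infty)+\sum_{\{x,y\}\subset Y}c(x,y).$$
There are at most $(N-1)^q$ such tuples, and the mean of $s(Y)$ over them is at most
$$\Big(4q+\frac{q^2}2\cdot\frac N{N-2}\Big)\Ram(X)\le2q^2\Ram(X).$$
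By \eqref{ram}, one of the independent tuples therefore satisfies
$$s(Y)\le2q^2\theta^{-q}(2\eps_0+\tau_N)\,r(f).$$

Let $S$ be the union of $S_f$ and of the good places at which one of the pairs occurring in $s(Y)$ meets, so that $\#S\le\#S_f+s(Y)$. At a place outside $S$, the points $0,1,\infty$ lie in distinct branches at $o$, so $o$ is the Gauss point of $z$. The elements of $Y$ are then integral with distinct reductions, and their differences are units. Hence Lemma \ref{loewner} applies.

Since $E_v(Y)\ge0$ at good places, \eqref{sumE} gives $\sum_{v\in S_f}E_v(Y)\le2\eps_0r(f)$. Summing the inequality of Lemma \ref{deep} over $S_f$, we get
$$(4g+2)\,\#S_f+\frac{r(f)}{96\,C}\le4g-4+2\,\#S_f+2s(Y)+2b\eps_0\,r(f).$$
As $\#S_f\ge1$, this contradicts \eqref{choice}.
\end{proof}

By Lemma \ref{hyper} there are polynomials $P,Q\in K[z]$ of degree less than $m$, not both zero, such that $Q(x)x'=P(x)$ for all but $\theta(N-1)$ points of $X^*$. We have $Q\ne0$, since otherwise $P$ would have too many roots. Set $V:=P/Q$, and call an index $i$ \emph{regular} if
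$$x_i\ne\infty,\qquad Q(x_i)\ne0\qquad\text{and}\qquad x_i'=V(x_i).$$
At most $\theta N+m\le2\theta N$ indices are not regular. So there are at least $N/2$ indices $i$ such that $i$ and $i+1$ are both regular. For each of them, differentiating $x_{i+1}=f(x_i)$ shows that $x_i$ is a zero of the rational function $V\circ f-f_zV-\dot f$. The degree of this function is at most $(d+1)m+4d<N/2$. The invariance of $V$ along part of the orbit is thus exact:
\begin{equation}\label{inv}
V\circ f=f_z\,V+\dot f .
\end{equation}

Consider $V$ as the rational vector field $V(z)\,\partial/\partial z$ on $\P^1_K$, with polar divisor $\mathcal P$, and read \eqref{inv} as an equality between rational sections of $f^*T\P^1$. The polar divisor of the left-hand side is $f^*\mathcal P$. That of the right-hand side is at most $\mathcal P$, because the tangent map of $f$ and the section $\dot f$ are regular. Hence $d\deg\mathcal P\le\deg\mathcal P$ and $\mathcal P=0$. In other words,
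$$V(z)=\alpha_0+\alpha_1z+\alpha_2z^2\qquad\text{with }\alpha_0,\alpha_1,\alpha_2\in K.$$
For distinct regular indices $i,j$, we therefore have
$$\frac{(x_i-x_j)'}{x_i-x_j}=\alpha_1+\alpha_2(x_i+x_j).$$
It follows that the cross-ratio of any four points with regular indices has derivative zero, and so belongs to $K^p$.

Finally, $\{0,\dots,N-1\}$ contains $\lfloor N/(2d+2)\rfloor>2\theta N$ disjoint blocks of $2d+2$ consecutive indices. One of these blocks consists of regular indices only, and Lemma \ref{key} is proved. \qed

\end{document}
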